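\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
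\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Symmetric gluing equations]{Symmetric gluing equations and flexible hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic structure of every amphicheiral closed hyperbolic rational homology $3$--sphere can be deformed through strictly convex real projective structures. In particular, infinitely many non-Haken manifolds admit such deformations. We also show that every amphicheiral hyperbolic two-bridge link with two components has finite volume strictly convex deformations, which answers a question of Ballas. The structures are solutions of projective gluing equations that are invariant under a finite group acting by isometries and by the duality of flags.
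\end{abstract}

\maketitle
\tableofcontents

\section*{Preface}

Let $M$ be an orientable hyperbolic $3$--manifold of finite volume. Through the Klein model, $M$ is the quotient of a strictly convex domain of $\rp^3$ by a discrete subgroup of $\PGL(4,\RR)$. Mostow--Prasad rigidity forbids deforming $M$ as a complete hyperbolic manifold, but not as a projective one. We say that $M$ \emph{flexes} if its hyperbolic structure is the endpoint of an arc of pairwise inequivalent, finite volume, strictly convex projective structures.

The classical source of such arcs is \emph{bending} along a closed embedded totally geodesic surface \cite{JM}. Cooper, Long and Thistlethwaite \cite{CLTh1,CLTh2} discovered by computer that some closed manifolds flex although they contain no incompressible surface at all. The phenomenon is rare: of the $4500$ census manifolds they examined, only $61$ deform even infinitesimally. Their work left open the problem of explaining these examples, that is, of finding a topological property that forces flexing in the absence of surfaces. For cusped manifolds the natural test cases are two-bridge knots and links, whose complements contain no closed essential surfaces. Ballas \cite{Bal} proved that four of the simplest ones do not flex, and asked whether any two-bridge knot or link does.

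In this paper we show that amphicheirality is such a property. Recall that a manifold is \emph{amphicheiral} if it has an orientation reversing self-homeomorphism.

\begin{theorem}\label{thm:closed}
Every amphicheiral closed hyperbolic rational homology $3$--sphere flexes. If it admits an orientation reversing involution, then its hyperbolic structure lies in a family of strictly convex structures of dimension at least three.
\end{theorem}

Every closed orientable non-Haken hyperbolic manifold is a rational homology sphere, so Theorem~\ref{thm:closed} applies to all the amphicheiral ones. These include Vol3, the main example of \cite{CLTh1}. To our knowledge, only finitely many flexible non-Haken manifolds were known.

\begin{corollary}\label{cor:nonhaken}
There are infinitely many closed non-Haken hyperbolic $3$--manifolds, of uniformly bounded volume, that flex.
\end{corollary}

Our second result gives a positive answer to the question of Ballas.

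\begin{theorem}\label{thm:bridge}
Let $p>2$ be even and suppose that $q^2\equiv-1 \pmod p$. Then the complement of the two-bridge link with fraction $q/p$ flexes.
\end{theorem}

These are exactly the amphicheiral hyperbolic two-bridge links with two components. There are infinitely many of them (take $q\geq3$ odd and $p=q^2+1$), and the simplest is $6^2_2$.

Both theorems are consequences of one count. For an isometry $g$ of $M$, let $n(g)$ be the number of cusps preserved by $g$. Set $\lambda(1)=0$, and for $g\neq1$ let $\lambda(g)$ be the sum of the following weights over the components of $\Fix(g)$.
\begin{center}
\medskip
\begin{tabular}{|l|c|}
\hline
Component of $\Fix(g)$ & Weight\\
\hline
point, where $g$ is a rotary reflection of angle $\varphi$ & $1+2\cos2\varphi$\\
geodesic joining cusps, where $g$ is a rotation of angle $\varphi$ & $-(1+2\cos\varphi)^2$\\
closed geodesic & $0$\\
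totally geodesic surface $\Sigma$ & $3\chi(\Sigma)$\\
\hline
\end{tabular}
\medskip
\end{center}
Here a rotary reflection of angle $\varphi$ has derivative with eigenvalues $-1,e^{\pm i\varphi}$.

\begin{theorem}\label{thm:count}
Let $M$ be an orientable hyperbolic $3$--manifold of finite volume, let $G$ be a group of isometries of $M$, and let $\eps:G\to\{\pm1\}$ be a homomorphism. Set
$$
d(G,\eps):=-\frac1{|G|}\sum_{g\in G}\eps(g)\big(\lambda(g)+n(g)\big).
$$
If $d(G,\eps)>0$, then the hyperbolic structure lies in a family of pairwise inequivalent, finite volume, strictly convex projective structures on $M$, parametrized by a real analytic set of dimension at least $d(G,\eps)$. In particular, $M$ flexes.
\end{theorem}

No smoothness or infinitesimal rigidity is assumed. We remark that our results do not decide whether a two-bridge \emph{knot} can flex, and that we do not claim to account for every example of \cite{CLTh1}.

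\subsection*{Summary of the main technique}

We start from the method of Ballas and Casella \cite{BC}, who build on Garoufalidis--Goerner--Zickert \cite{GGZ}. They attach an \emph{incomplete flag}, namely a point and a plane containing it, to each cusp. They then label the edges of a finite \emph{monodromy complex} by projective transformations, in such a way that peripheral paths preserve the flags. The labels define a projective structure when they form a cocycle, and this condition is a finite system of real \emph{gluing equations}. Thurston's equations sit inside this system as the locus where all flags are tangent to a quadric.

The system has a symmetry that Thurston's equations do not see. An incomplete flag is a self-dual object, so the polarity with respect to the quadric acts on the solutions, and it fixes the hyperbolic ones. We write a version of the equations on which both the polarity and the isometries of $M$ act (cf. \S\ref{subsec:equations}). Near the complete structure we reduce them to a single equation $\kappa(h)=0$, where $\kappa$ is equivariant and, because of the polarity, \emph{odd} (cf. Theorem~\ref{thm:reduction}).

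On the manifold itself there are never more unknowns than equations. We therefore look only for solutions on which $g\in G$ acts trivially when $\eps(g)=1$, and acts as the polarity when $\eps(g)=-1$. For these, the number of unknowns minus the number of equations is $d(G,\eps)$, by a Lefschetz formula (cf. Lemma~\ref{lem:count}). An underdetermined real system may still have no non-trivial solution, but the Borsuk--Ulam theorem excludes this for odd systems.

\subsection*{Motivation}

Amphicheirality has been used before to produce deformations. Heusener and Porti \cite{HP} showed that the orbifold with cone angle $2\pi/n$ along the figure-eight knot flexes for large $n$. Ballas \cite{Bal} extended this to amphicheiral knots that satisfy two cohomological rigidity hypotheses, again for large $n$. These are the closest earlier results that we know. In \S\ref{subsec:orbifolds} we remove both the hypotheses and the restriction on $n$. Recent work of Monroe \cite{Mon} approaches flexibility from a different direction, by bending along branched totally geodesic complexes.

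Several of our ingredients are classical. Counts of expected dimension appear for reflection orbifolds in \cite{CHL} and for orientable orbifolds in \cite{Por}. Lefschetz numbers are a standard way to produce cohomology classes of arithmetic groups (see for instance \cite{Roh}). The reduction to $\kappa$ is Kuranishi's method \cite{GM}, and the use of the Borsuk--Ulam theorem for odd equations comes from bifurcation theory \cite{FR}. Our contribution is to combine them with the polarity. This converts a Lefschetz number of \emph{either sign} into real solutions, rather than just infinitesimal ones.

\subsection*{Organization of paper}

Section~\ref{sec:background} fixes notation and collects the results that we quote on convexity and rigidity. Section~\ref{sec:equations} defines and reduces the gluing equations, and Section~\ref{sec:count} contains the proof of Theorem~\ref{thm:count}. Theorems~\ref{thm:closed} and~\ref{thm:bridge} and Corollary~\ref{cor:nonhaken} are proved in Section~\ref{sec:amph}. Section~\ref{sec:examples} treats knots and their cyclic orbifolds.

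\section{Background}\label{sec:background}

\subsection{Flags and polarity}\label{subsec:flags}

Fix a bilinear form $\langle\cdot,\cdot\rangle$ of signature $(3,1)$ on $\RR^4$. We write $X^*$ for the adjoint of a matrix $X$, and $V^\flat:=\langle V,\cdot\rangle$ for $V\in\RR^4$. The isometry group of $\HH^3$ is $\mathrm{O}^+(3,1)$.

An \emph{(incomplete) flag} is a pair consisting of a point of $\rp^3$ and a plane through it. Taking orthogonal complements exchanges points with planes, and hence defines an involution on flags, called the \emph{polarity}. The flags that it fixes are the \emph{tangent flags} $([V],V^\perp)$, where $V$ is a null vector. The polarity conjugates the action of a matrix $A$ to that of
$$
\theta(A):=(A^*)^{-1}.
$$
The automorphism $\theta$ fixes $\mathrm{O}^+(3,1)$ pointwise. We use the same letter for its derivative $X\mapsto -X^*$, which splits $\fg:=\mathfrak{sl}(4,\RR)$ as
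$$
\fg=\fs\oplus\fv,\qquad\text{where}\qquad \theta|_{\fs}=1\quad\text{and}\quad\theta|_{\fv}=-1.
$$
Thus $\fs=\mathfrak{so}(3,1)$, while $\fv$ is the space of traceless self-adjoint matrices. The latter is an irreducible self-dual representation of $\SO^+(3,1)$ of dimension nine.

To the tangent flag at a null vector $V$ we associate the abelian subalgebra
$$
\fu_V:=\{V\otimes W^\flat-W\otimes V^\flat \mid W\in V^\perp\}\subset\fs
$$
and the group $U_V:=\exp\fu_V\cong\RR^2$. This is the group of parabolic isometries that preserve the flag.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item The vectors of $\fv$ fixed by a lattice of $U_V$ are the multiples of $V\otimes V^\flat$.
\item A rotation of $\HH^3$ of angle $\varphi$ has trace $(1+2\cos\varphi)^2$ on $\fv$. A rotary reflection of angle $\varphi$ has trace $1+2\cos2\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complexification of $\fv$ is the irreducible representation $\Sym^2\boxtimes\Sym^2$ of $\SL(2,\CC)\times\SL(2,\CC)$. A lattice of $U_V$ is Zariski dense in a maximal unipotent subgroup, so it fixes exactly the highest weight line. It visibly fixes $V\otimes V^\flat$, which proves (1).

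The trace of $A\in\mathrm{O}^+(3,1)$ on $\fv$ is $\frac12\big((\tr A)^2+\tr A^2\big)-1$. For (2), substitute the eigenvalues $1,\pm1,e^{i\varphi},e^{-i\varphi}$.
\end{proof}

\subsection{Convexity and rigidity}\label{subsec:quoted}

Henceforth $M=\HH^3/\Gamma$ is orientable and of finite volume, $\rho_0$ is the inclusion of $\Gamma$ in $\SL(4,\RR)$, and $G$ is a group of isometries of $M$, necessarily finite. Let $N\subset M$ be the complement of a $G$--invariant family of disjoint open horocusps. If $M$ is closed then $N=M$, and all conditions on $\partial N$ below are empty.

The boundary components of the universal cover $\wt N\subset\HH^3$ are horospheres. Each such horosphere $S$ has the equation $\langle x,V_S\rangle=-1$ for a unique null vector $V_S$, and so carries a tangent flag. We write $U_S$ and $\fu_S$ for the associated group and algebra. The stabilizer $\Gamma_S$ of $S$ in $\Gamma$ is a lattice in $U_S$.

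\begin{theorem}\label{thm:open}
Let $\rho:\Gamma\to\SL(4,\RR)$ be sufficiently close to $\rho_0$. Suppose that, for each $S$, the restriction $\rho|_{\Gamma_S}$ is conjugate to an isomorphism onto a lattice of $U_S$. Then $\rho$ is the holonomy of a finite volume strictly convex projective structure on $M$.
\end{theorem}

For closed $M$, proper convexity is due to Koszul \cite{Kos} and strict convexity to Benoist \cite{Ben}. For cusped $M$, the openness theorem of Cooper--Long--Tillmann \cite{CLTi2} gives a properly convex structure whose ends are generalized cusps. Their holonomy is that of hyperbolic cusps, so the volume is finite \cite[Theorem 0.6]{BCL}. As $\Gamma$ is hyperbolic relative to its cusp groups, the structure is strictly convex by \cite[Theorem 0.15]{CLTi1}.

All cohomology groups below are twisted by $\Ad\rho_0$. Since $\Gamma$ is Zariski dense in $\SO(3,1)$, we have $H^0(N;\fg)=0$. We also need infinitesimal rigidity, which is due to Weil for closed manifolds and to Garland \cite{Gar} for cusped ones (see \cite[Chapter 8]{Kap}).

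\begin{theorem}\label{thm:rigid}
A class in $H^1(N;\fs)$ whose restriction to every cyclic subgroup of every $\Gamma_S$ vanishes is zero.
\end{theorem}

\section{Gluing equations with symmetry}\label{sec:equations}

In this section we write the gluing equations and reduce them to an odd map. In \cite{BC} the labels of the monodromy complex are expressed through edge ratios, triple ratios and gluing parameters on an ideal triangulation. Such a triangulation need not be $G$--invariant, and it is not available when $M$ is closed. We therefore use an invariant triangulation of $N$ as monodromy complex, and take the labels themselves as unknowns.

\subsection{The monodromy complex}\label{subsec:complex}

Choose a $G$--invariant triangulation of $N$ \cite{Ill}, subdivide it barycentrically, and lift it to $\wt N$. The vertices of each simplex are ordered by the dimensions of the cells of which they are barycenters. This order is preserved by $G$. In particular, an isometry that preserves a simplex fixes it pointwise.

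Let $C^k(N;\fg)$ be the space of $\fg$--valued functions $a$ on the $k$--simplices of $\wt N$ such that $a(\gamma s)=\Ad(\gamma)a(s)$ for all $\gamma\in\Gamma$. Let $C^k(N,\partial N;\fg)$ be the subspace of functions that vanish on $\partial\wt N$, and let $\delta$ be the coboundary. These spaces are finite dimensional, and we fix norms on them. The involution $\theta$ acts on the values of cochains, and $g\in G$ acts by
$$
(g\cdot a)(s):=\Ad(\wt g)\,a(\wt g^{-1}s),
$$
where $\wt g\in\mathrm{O}^+(3,1)$ is any lift of $g$. The two actions commute with each other and with $\delta$.

\subsection{Gluing equations}\label{subsec:equations}

Let $\cA\subset C^1(N;\fg)$ be the space of cochains whose restriction to each horosphere $S$ is a cocycle with values in $\fu_S$, and let $\cB:=C^2(N,\partial N;\fg)$. Given $a\in\cA$, we label each edge $xy$, with $x<y$, by $c_{xy}:=\exp a(xy)$, and we set $c_{yx}:=c_{xy}^{-1}$. Thus the labels along $S$ preserve the flag of $S$. For $a$ near $0$ and each triangle $x<y<z$, define
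$$
F(a)(xyz):=\log\big(c_{xy}\,c_{yz}\,c_{zx}\big),
$$
using the principal logarithm. This vanishes on boundary triangles because $U_S$ is abelian. Hence $F$ is an analytic map from a neighborhood of $0$ in $\cA$ to $\cB$. Its derivative at $0$ is $\delta$, and it commutes with $G$ and with $\theta$. The \emph{gluing equations} are
\begin{equation}\label{eq:gluing}
F(a)=0.
\end{equation}

If $a$ solves \eqref{eq:gluing}, then the product of the labels along an edge path of $\wt N$ depends only on its endpoints $x,y$. We denote it by $c(x,y)$, and note that $c(\gamma x,\gamma y)=\gamma\,c(x,y)\,\gamma^{-1}$. Fix a base vertex $x_0$ and set
\begin{equation}\label{eq:holonomy}
\rho_a(\gamma):=c(x_0,\gamma x_0)\,\gamma,\qquad\gamma\in\Gamma.
\end{equation}

\begin{lemma}\label{lem:holonomy}
If $a$ is a sufficiently small solution of \eqref{eq:gluing}, then $\rho_a$ is the holonomy of a finite volume strictly convex projective structure on $M$.
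\end{lemma}

\begin{proof}
The equivariance of $c$ shows that $\rho_a$ is a homomorphism, and $\rho_a\to\rho_0$ as $a\to0$. If $x$ is a vertex of $S$ and $\gamma\in\Gamma_S$, then
$$
\rho_a(\gamma)=c(x_0,x)\,\big(c(x,\gamma x)\,\gamma\big)\,c(x_0,x)^{-1}.
$$
The middle factor lies in $U_S$. As a function of $\gamma$ it is a homomorphism close to the inclusion, hence an isomorphism onto a lattice. Now apply Theorem~\ref{thm:open}.
\end{proof}

\begin{remark}\label{rem:flags}
Moving the flag of $S$ by $c(x_0,x)$, for any vertex $x$ of $S$, gives a $\rho_a$--equivariant flag decoration of the cusps. If $M$ is cusped, it has a geometric ideal triangulation by a theorem of Ge \cite{Ge}. The conditions that define a triangulation of flags are open, so our small solutions also give points of the deformation space of \cite{BC} for that triangulation. We will not use this.
\end{remark}

The equations \eqref{eq:gluing} are not independent, as there is one relation for each tetrahedron. We need it only in the following approximate form.

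\begin{lemma}\label{lem:bianchi}
There is a constant $C$ such that $|\delta F(a)|\leq C\,|a|\,|F(a)|$ for all small $a\in\cA$.
\end{lemma}

\begin{proof}
Consider a tetrahedron with vertices $0<1<2<3$, and let $f_{ijk}:=c_{ij}c_{jk}c_{ki}$. Then
$$
f_{012}\,f_{023}=c_{01}c_{12}c_{23}c_{30}=\big(c_{01}\,f_{123}\,c_{01}^{-1}\big)\,f_{013}.
$$
Taking logarithms gives $\delta F(a)(0123)=O\big(|F(a)|^2+|a|\,|F(a)|\big)$. Since $F(a)=O(|a|)$ and there are finitely many orbits of tetrahedra, the result follows.
\end{proof}

\subsection{Unknowns and obstructions}\label{subsec:TO}

Let $\cE:=\cA\cap\delta C^0(N;\fg)$, and define
$$
\cT:=\ker(\delta|_{\cA})\,/\,\cE,\qquad\text{and}\qquad\cO:=\ker(\delta|_{\cB})\,/\,\delta\cA .
$$
Roughly speaking, $\cT$ and $\cO$ are the unknowns and the equations that remain after linear elimination. The next result shows that neither has a hyperbolic part.

\begin{lemma}\label{lem:TO}
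The involution $\theta$ acts as $-1$ on $\cT$ and on $\cO$. As representations of $G$,
$$
\cT\cong\ker\big(H^1(N;\fv)\to H^1(\partial N;\fv)\big),\qquad\text{and}\qquad\cO\cong H^2(N,\partial N;\fv).
$$
\end{lemma}

\begin{proof}
All the spaces involved split into an $\fs$--part and a $\fv$--part. As $\fu_S\subset\fs$, the $\fv$--part of $\cA$ is $C^1(N,\partial N;\fv)$. So the $\fv$--part of $\cO$ is $H^2(N,\partial N;\fv)$. The $\fv$--part of $\cT$ is the image of $H^1(N,\partial N;\fv)$ in $H^1(N;\fv)$, which is the stated kernel. It remains to show that the $\fs$--parts $\cT_\fs$ and $\cO_\fs$ vanish.

Let $I\subset H^1(\partial N;\fs)$ be the subspace of classes represented by cocycles with values in the algebras $\fu_S$, and let
$$
P:=\{x\in H^1(N;\fs)\mid x|_{\partial N}\in I\}.
$$
Identify $\fs$ with $\mathfrak{sl}(2,\CC)$ so that $\fu_S$ is strictly upper triangular, and let $\mathfrak h$ be the diagonal subalgebra. For $1\neq\gamma\in\Gamma_S$ we have $(\Ad\gamma-1)\mathfrak h=\fu_S$. Hence classes in $I$ vanish on cyclic subgroups, and $P=0$ by Theorem~\ref{thm:rigid}. Since $\cT_\fs$ injects into $P$, it is zero.

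Next we claim that $I$ is its own orthogonal for the cup product pairing defined by the Killing form. It is isotropic because $\fu_S$ is, so it is enough to compute real dimensions on one torus $T=S/\Gamma_S$. We have $H^0(T;\fs)=\fu_S$. Poincar\'e duality and $\chi(T)=0$ then give $\dim H^1(T;\fs)=4$. The space $H^1(T;\fu_S)=\Hom(\Gamma_S,\fu_S)$ also has dimension $4$, and the kernel of its map to $H^1(T;\fs)$ is isomorphic to $H^0(T;\fs/\fu_S)\cong\mathfrak h$, of dimension $2$. So $I$ is half-dimensional, which proves the claim.

By definition, $\cO_\fs$ is the quotient of $H^2(N,\partial N;\fs)$ by the image of $I$ under the connecting homomorphism. Poincar\'e--Lefschetz duality identifies $H^2(N,\partial N;\fs)^*$ with $H^1(N;\fs)$, and the transpose of the connecting homomorphism with restriction to $\partial N$, up to sign. Therefore
$$
\cO_\fs^*\cong\{x\in H^1(N;\fs)\mid x|_{\partial N}\in I^\perp\}=P=0.\qedhere
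$$
\end{proof}

\subsection{The reduced equation}\label{subsec:reduction}

The finite group $G\times\langle\theta\rangle$ acts linearly on $\cA$ and $\cB$. Choosing invariant complements, we write
$$
\cA=\cE\oplus\cT\oplus\cW,\qquad\text{and}\qquad\cB=\delta\cW\oplus\cO\oplus\cW',
$$
where $\cE\oplus\cT=\ker(\delta|_\cA)$ and $\delta\cW\oplus\cO=\ker(\delta|_\cB)$. In particular, $\delta$ is injective on $\cW$ and on $\cW'$.

By the implicit function theorem, for small $h\in\cT$ there is a unique small $w(h)\in\cW$ such that $F(h+w(h))$ has no component in $\delta\cW$. Let
$$
a(h):=h+w(h),
$$
and let $\kappa(h)$ be the component of $F(a(h))$ in $\cO$.

\begin{theorem}\label{thm:reduction}
On a small invariant ball about $0$ in $\cT$, the following hold.
\begin{enumerate}
\item The map $\kappa$ is analytic, $G$--equivariant and odd.
\item If $\kappa(h)=0$, then $a(h)$ solves the gluing equations \eqref{eq:gluing}.
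\item If $h\neq h'$ are zeros of $\kappa$, then $\rho_{a(h)}$ and $\rho_{a(h')}$ are not conjugate in $\PGL(4,\RR)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By uniqueness, $w$ commutes with $G$ and with $\theta$, and hence so does $\kappa$. Then $\kappa(-h)=-\kappa(h)$ by Lemma~\ref{lem:TO}. This proves (1).

If $\kappa(h)=0$ and $a=a(h)$, then $F(a)\in\cW'$. As $\delta$ is injective there, Lemma~\ref{lem:bianchi} gives $|F(a)|\leq C'|a|\,|F(a)|$ for a constant $C'$. For small $h$ this forces $F(a)=0$, which proves (2).

Suppose that (3) fails on every ball. Then there are sequences of solutions $a\neq a'$ in $\cT\oplus\cW$, tending to $0$, and matrices $B$ such that $\rho_{a'}(\gamma)=\pm B^{-1}\rho_a(\gamma)B$ for all $\gamma$. (We omit the index of the sequence.) Every element of $\Gamma$ has positive trace, so the signs are eventually $+$ on a finite generating set, and hence on $\Gamma$. After rescaling $B$ to have norm one, every limit of $B$ commutes with $\Gamma$, so it is a non-zero scalar. Thus we may normalize so that $B\in\SL(4,\RR)$ and $B\to1$.

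Let $c,c'$ be the labels of $a,a'$, and define $k(x):=c(x_0,x)^{-1}B\,c'(x_0,x)$ for each vertex $x$. From \eqref{eq:holonomy} we get $c(x_0,\gamma x)=\rho_a(\gamma)c(x_0,x)\gamma^{-1}$, and similarly for $c'$. It follows that
$$
k(\gamma x)=\gamma\,k(x)\,\gamma^{-1},\qquad\text{and}\qquad c'_{xy}=k(x)^{-1}c_{xy}\,k(y).
$$
Hence $b:=\log k$ belongs to $C^0(N;\fg)$ and tends to $0$. The second identity expresses $a'$ as an analytic function of $(a,b)$. This function equals $a$ when $b=0$, and its derivative in $b$ at the origin is $\delta$. So
\begin{equation}\label{eq:gauge}
|a'-a-\delta b|\leq C''\big(|a|+|b|\big)\,|b|.
\end{equation}
On the other hand, the linear map $(u,b)\mapsto u-\delta b$ is injective on $(\cT\oplus\cW)\times C^0(N;\fg)$. Indeed, $u=\delta b$ implies $u\in\cE$, so $u=0$, and then $b\in H^0(N;\fg)=0$. Thus the left side of \eqref{eq:gauge} is at least a fixed positive multiple of $|a'-a|+|b|$. It follows that eventually $b=0$ and $a'=a$, a contradiction.
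\end{proof}

\section{Counting symmetric solutions}\label{sec:count}

For a representation $E$ of $G$ and a homomorphism $\eps:G\to\{\pm1\}$, we write
$$
E^\eps:=\{e\in E\mid g\cdot e=\eps(g)e\ \text{ for all } g\in G\}.
$$
On $\cT$ and $\cO$, these are the vectors on which $g$ acts as the identity if $\eps(g)=1$, and as the polarity otherwise.

\subsection{A Lefschetz formula}

\begin{lemma}\label{lem:count}
We have $\dim\cT^\eps-\dim\cO^\eps=d(G,\eps)$.
\end{lemma}

\begin{proof}
Let $g\in G$. Its trace on $C^k(N,\partial N;\fv)$ is a sum over the $k$--simplices of $N$ that are fixed by $g$ and not contained in $\partial N$. Each of them contributes the trace on $\fv$ of the lift of $g$ that fixes a lift of the simplex. This trace is constant along each component $Y$ of $\Fix(g)\cap N$, and it is given by Lemma~\ref{lem:linear}(2). In the alternating sum over $k$ it is multiplied by $\chi(Y,Y\cap\partial N)$. This number is $1$ for a point, $-1$ for an arc, $0$ for a circle, $\chi(Y)$ for a surface, and $0$ for $N$ itself. A plane reflection has $\varphi=0$ and trace $3$. Comparing with the table in the preface, the Hopf trace formula gives
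$$
\sum_k(-1)^k\tr\big(g\mid H^k(N,\partial N;\fv)\big)=\lambda(g).
$$
The terms with $k=0$ and $k=3$ vanish, by $H^0(N;\fv)=0$ and duality. By Lemma~\ref{lem:TO}, the term with $k=2$ is $\tr(g\mid\cO)$, and there is an exact sequence
$$
0\to H^0(\partial N;\fv)\to H^1(N,\partial N;\fv)\to\cT\to0.
$$
By Lemma~\ref{lem:linear}(1), the space $H^0(\partial N;\fv)$ has one basis vector for each cusp, given by $V_S\otimes V_S^\flat$ on the horospheres $S$ above it. The group $G$ permutes this basis, so the trace of $g$ on it is $n(g)$. Therefore
$$
\tr(g\mid\cT)-\tr(g\mid\cO)=-\lambda(g)-n(g).
$$
Now multiply by $\eps(g)$ and average over $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}\label{subsec:proof_count}

Let $r:=\dim\cT^\eps$ and $s:=\dim\cO^\eps$, so that $r-s=d(G,\eps)>0$ by Lemma~\ref{lem:count}. If $h\in\cT^\eps$, then Theorem~\ref{thm:reduction}(1) gives
$$
g\cdot\kappa(h)=\kappa(\eps(g)h)=\eps(g)\kappa(h).
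$$
So $\kappa$ restricts to an odd analytic map from a ball in $\cT^\eps$ to $\cO^\eps$. Let $\cZ$ be the zero set of this restriction.

By the Borsuk--Ulam theorem, an odd continuous map from an $s$--sphere to $\RR^s$ has a zero. Hence, in every small sphere about $0$ in $\cT^\eps$, the set $\cZ$ meets every great $s$--sphere. A generic great $s$--sphere in an $(r-1)$--sphere misses a given analytic subset of dimension less than $r-s-1$. Thus $\cZ$ meets every small sphere in a non-empty set of dimension at least $r-s-1$. It follows that $\cZ$ has dimension at least $r-s$ at $0$.

By Theorem~\ref{thm:reduction}(2) and Lemma~\ref{lem:holonomy}, each small $h\in\cZ$ gives a finite volume strictly convex structure with holonomy $\rho_{a(h)}$, and $h=0$ gives the hyperbolic one. These structures are pairwise inequivalent by Theorem~\ref{thm:reduction}(3). Finally, $0$ is not isolated in $\cZ$, so the curve selection lemma provides an embedded arc in $\cZ$ that starts at $0$. Hence $M$ flexes. \qed

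\begin{remark}\label{rem:extend}
Let $H$ be a subgroup of $\ker\eps$, and let $\Gamma_H$ be the group of all lifts of elements of $H$. For $h\in\cZ$ the cochain $a(h)$ is $H$--invariant, so formula \eqref{eq:holonomy} extends $\rho_{a(h)}$ to $\Gamma_H$. If $M$ is closed, the boundary of the convex domain is the closure of the set of attracting fixed points of $\rho_{a(h)}(\Gamma)$ \cite{Ben}. It is then preserved by $\rho_{a(h)}(\Gamma_H)$, which normalizes this group. So the structures descend to the orbifold $M/H$.
\end{remark}

\section{Amphicheiral manifolds}\label{sec:amph}

We now evaluate $d(G,\eps)$ for cyclic groups. We denote by $o$ the orientation character, and by $\Lambda(f)$ the ordinary Lefschetz number of a map $f$. We recall that $\Lambda(f)=\chi(\Fix f)$ for a simplicial map of finite order. We also recall that, by Mostow--Prasad rigidity, each self-homeomorphism of $M$ is homotopic to a unique isometry.

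\begin{lemma}\label{lem:average}
Let $\varphi$ have order $2m$ in $\RR/2\pi\ZZ$. The average of $1+2\cos2j\varphi$ over the odd integers $0<j<2m$ is
$$
\alpha_m:=\begin{cases}3,&\text{if } m=1,\\-1,&\text{if } m=2,\\1,&\text{if } m\geq3.\end{cases}
$$
\end{lemma}

\begin{proof}
The first two cases are immediate. If $m\geq3$, then $e^{4i\varphi}$ is an $m$--th root of unity different from $1$. So $\sum_je^{2ij\varphi}=e^{2i\varphi}\sum_{l=0}^{m-1}e^{4il\varphi}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:closed}}

Let $\sigma$ be an orientation reversing isometry of $M$. After replacing it by an odd power, we may assume that its order is $2m$, where $m$ is a power of two. Let $G:=\langle\sigma\rangle$. Since $M$ is a rational homology sphere,
$$
\chi(\Fix\sigma)=\Lambda(\sigma)=1-(-1)=2.
$$
As $M$ is closed, $n$ vanishes identically, and $\lambda$ vanishes on orientation preserving isometries. The odd powers of $\sigma$ all generate $G$, so they have the same fixed set. We claim that the average of $\lambda$ over them is $2\alpha_m$.

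If $m=1$, then $\Fix(\sigma)$ consists of surfaces and of isolated points with $\varphi=\pi$. Hence $\lambda(\sigma)=3\chi(\Fix\sigma)=6$. If $m\geq2$, then $\sigma$ is not locally a plane reflection, so $\Fix(\sigma)$ consists of exactly two points. At each of them the derivative of $\sigma$ has order $2m\geq4$, and hence so does the angle $\varphi$. The claim now follows from Lemma~\ref{lem:average}.

We conclude that
$$
d(G,o)=\alpha_m,\qquad\text{and}\qquad d(G,1)=-\alpha_m.
$$
One of these is positive, so $M$ flexes by Theorem~\ref{thm:count}. If $M$ has an orientation reversing involution, then the isometry homotopic to it is an involution too. In that case we can take $m=1$, and $d(G,o)=3$. \qed

\subsection{Proof of Theorem~\ref{thm:bridge}}\label{subsec:proof_bridge}

We prove a more general statement.

\begin{theorem}\label{thm:links}
Let $L=K_1\cup K_2\subset S^3$ be a hyperbolic link with non-zero linking number. Suppose that an orientation reversing homeomorphism $f$ of $S^3$ exchanges $K_1$ and $K_2$. Then $M=S^3\setminus L$ flexes.
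\end{theorem}

\begin{proof}
Orient $L$, and write $f(K_1)=e_1K_2$ and $f(K_2)=e_2K_1$ with $e_i=\pm1$. Then
$$
e_1e_2\lk(K_1,K_2)=\lk\big(f(K_1),f(K_2)\big)=-\lk(K_1,K_2),
$$
so $e_1e_2=-1$. Thus $f^2$ preserves the orientation of $S^3$ and reverses both components. It therefore acts as $-1$ on the first homology of both boundary tori $T_1,T_2$ of $N$.

Let $\sigma$ be the isometry homotopic to $f|_M$. On each flat torus $T_i$, the map $\sigma^2$ is an isometry with linear part $-1$, so it is an involution with four fixed points. It follows that $\sigma$ has order four. Moreover, $\Fix(\sigma^2)$ consists of closed geodesics and of four geodesics joining cusps, all with rotation angle $\pi$. Hence $\lambda(\sigma^2)=-4$.

The fixed points of $\sigma$ are isolated and have angle $\pm\pi/2$, so each has weight $-1$. Their number is the Lefschetz number of $\sigma$ on $N$. The trace of $\sigma$ on $H_1(N)$ is $0$, because the meridians are exchanged up to sign. The group $H_2(N)$ is generated by $[T_1]=-[T_2]$, and $\sigma_*[T_1]=-[T_2]$ because $\sigma$ reverses orientation. So there are $1-0+1=2$ fixed points. We obtain the following values.
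\begin{center}
\medskip
\begin{tabular}{|c|c|c|c|c|}
\hline
$g$ & $1$ & $\sigma$ & $\sigma^2$ & $\sigma^3$\\
\hline
$\lambda(g)$ & $0$ & $-2$ & $-4$ & $-2$\\
\hline
$n(g)$ & $2$ & $0$ & $2$ & $0$\\
\hline
\end{tabular}
\medskip
\end{center}
Thus $d(\langle\sigma\rangle,1)=-\frac14(2-2-2-2)=1$, and Theorem~\ref{thm:count} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bridge}]
The link has two components since $p$ is even. As $p>2$, we have $q\not\equiv\pm1\pmod p$, so it is not a torus link, and hence it is hyperbolic \cite{Men}. By Schubert's classification \cite{Sch}, the condition $q^2\equiv-1\pmod p$ implies that it is equivalent to its mirror image. Every two-bridge link has an orientation preserving symmetry that exchanges its components. Composing with it if necessary, we obtain a homeomorphism $f$ as in Theorem~\ref{thm:links}.

Finally, $-1$ is not a square modulo $4$, so $p\equiv2\pmod4$. The number $p$ is the determinant of the link. Evaluating the Conway polynomial at $2i$ shows that it is congruent to $2\lk(K_1,K_2)$ modulo $4$. Hence the linking number is odd, and Theorem~\ref{thm:links} applies.
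\end{proof}

\subsection{Proof of Corollary~\ref{cor:nonhaken}}

Fix a link $L$ as in Theorem~\ref{thm:bridge}, with linking number $\ell$, and let $f$ be as above. Let $M_k$ be obtained by surgery on $L$ with slopes $(k,-k)$, for a positive integer $k$. The map $f$ exchanges the components and changes the sign of slopes, so it extends to an orientation reversing homeomorphism of $M_k$. The group $H_1(M_k;\ZZ)$ is finite, of order $k^2+\ell^2$, so the manifolds $M_k$ are pairwise distinct. By Thurston's Dehn surgery theorem, for large $k$ they are hyperbolic, with volume less than that of $S^3\setminus L$. They flex by Theorem~\ref{thm:closed}.

It remains to see that $M_k$ is non-Haken for large $k$. We use two known facts about the exterior $N$ of a hyperbolic two-bridge link.
\begin{enumerate}
\item Every closed incompressible surface in $N$ is boundary parallel \cite{GL}.
\item There is a constant $C$ such that every essential surface in $N$, with non-empty boundary and no meridional boundary curves, has a boundary slope of absolute value at most $C$.
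\end{enumerate}
The second is a consequence of the classification of Floyd and Hatcher \cite{FH}. The pairs of boundary slopes, computed explicitly in \cite{HS}, lie in finitely many families, along each of which the smaller of the two absolute values is bounded.

Suppose that $M_k$ contains a closed incompressible surface, and isotope it to meet the cores of the surgery tori minimally. If it misses them, then by (1) it is parallel to a component of $\partial N$, and so it compresses in $M_k$. Otherwise it meets $N$ in an essential surface all of whose boundary slopes are $\pm k$. For $k>C$ this contradicts (2). \qed

\section{Examples}\label{sec:examples}

We close with two applications to knots.

\subsection{Strongly positive amphicheiral knots}

A knot is \emph{strongly positive amphicheiral} if some orientation reversing involution of $S^3$ preserves the knot together with its orientation.

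\begin{theorem}
The complement of every hyperbolic strongly positive amphicheiral knot has a family of finite volume strictly convex structures of dimension at least three.
\end{theorem}

\begin{proof}
The involution is homotopic to an isometric involution $\sigma$ of the complement. It reverses the meridian, so $\Lambda(\sigma)=2$ on $N$. Its fixed set consists of surfaces and of points with $\varphi=\pi$, so $\lambda(\sigma)=3\Lambda(\sigma)=6$. Since $n(1)=n(\sigma)=1$, we get $d(\langle\sigma\rangle,o)=-\frac12(1-7)=3$.
\end{proof}

An example is the knot $10_{123}$. It is alternating, so its complement contains no closed embedded totally geodesic surface \cite{MR}.

By contrast, the figure-eight knot complement has an orientation reversing isometry $\sigma$ of order four with two fixed points, whose square fixes only a closed geodesic. This gives $d(\langle\sigma\rangle,1)=0$ and $d(\langle\sigma\rangle,o)=-1$, in agreement with the rigidity proved in \cite{HP,Bal}.

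\subsection{Cyclic orbifolds}\label{subsec:orbifolds}

Let $O_k(K)$ be the orbifold with underlying space $S^3$ and cone angle $2\pi/k$ along a knot $K$, where $k\geq2$.

\begin{theorem}
If $K$ is amphicheiral and $O_k(K)$ is hyperbolic, then $O_k(K)$ flexes.
\end{theorem}

\begin{proof}
By Mostow rigidity, $O_k(K)$ has an orientation reversing isometry $\sigma$, and we may assume that its order is a power of two. If $\sigma$ fixed a surface, then by Smith theory this would be a sphere. It cannot contain the non-trivial knot $K$, so it would meet $K$ in at most two points, and would be a totally geodesic suborbifold of positive Euler characteristic. This is impossible. As $\Lambda(\sigma)=2$ on $S^3$, it follows that $\sigma$ has exactly two fixed points. A finite order map of a circle with finitely many fixed points has either zero or two of them, so either both points lie on $K$ or neither does.

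Let $M$ be the $k$--fold cyclic branched cover, with deck group $H$, and let $G$ be the group of all lifts of powers of $\sigma$. The orientation reversing elements of $G$ have only isolated fixed points, and these points form two $G$--orbits, lying above the fixed points of $\sigma$. Their stabilizers $G_x$ all have the same order $2m$.

We claim that $G_x$ is cyclic, generated by a rotary reflection whose angle has order $2m$. If $x$ does not lie above $K$, then $G_x\cong\langle\sigma\rangle$ and the claim is clear. Otherwise $G_x$ preserves the branching axis through $x$. Since it contains no plane reflection, its orientation reversing elements reverse the axis. So $G_x$ acts on the normal plane faithfully and by rotations, which proves the claim.

Summing over the two orbits and using Lemma~\ref{lem:average}, we find
$$
\sum_{o(g)=-1}\lambda(g)=2\cdot\frac{|G|}{2m}\cdot m\,\alpha_m=|G|\,\alpha_m .
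$$
Hence $d(G,o)=\alpha_m$ and $d(G,1)=-\alpha_m$, and one of them is positive. Both characters are trivial on $H$. By Remark~\ref{rem:extend}, the structures given by Theorem~\ref{thm:count} descend to $M/H=O_k(K)$.
\end{proof}

\end{document}
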